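\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[shortlabels]{enumitem}

\newcommand{\eps}{\varepsilon}
\newcommand{\rmRe}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sch}{\mathcal{S}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Completeness for the hypoelliptic Laplacian]{Completeness of eigenfunctions for the hypoelliptic Laplacian with a generic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the scalar hypoelliptic Laplacian with a potential on a closed real-analytic Riemannian manifold of any dimension. For a dense $G_\delta$ set of smooth potentials, we prove that every eigenvalue is simple, that the eigenfunctions are complete in $L^2$, and that after a universal time the eigenfunction expansion of the semigroup is Abel summable in operator norm. The main step is a resolvent bound $\exp(r^\kappa)$ on a sequence of circles of radius $r$, with $\kappa<3/2$ in every dimension. To obtain it, we use rapid oscillations of the potential to recover the dependence of a quasimode on the velocity.
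\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected real-analytic Riemannian manifold of dimension $n\geq1$, and write $(x,y)$ for a point of $TM$. For $V\in C^\infty(M;\R)$, let
\begin{equation}\label{eq:L}
L_V=-\Delta_y+|y|^2+Y-\nabla V(x)\cdot\nabla_y
\end{equation}
on $L^2(TM)$, where $Y$ generates the geodesic flow. This is Bismut's hypoelliptic Laplacian on functions \cite{Bismut,BL}, also called the geometric Kramers--Fokker--Planck operator. Up to an affine change of the spectral parameter, friction and temperature can be absorbed by rescaling the metric and $V$. The resolvent of $L_V$ is compact, and we ask whether the eigenfunctions suffice to describe the semigroup $\ee^{-tL_V}$.

When $M$ is a circle and $V=0$, Fourier series split $L_V$ into shifted harmonic oscillators. Mityagin, Siegl, and Viola \cite{MSV} used this to find the complex times at which the semigroup is bounded. They also showed that its eigenfunction expansion converges absolutely after an explicit time, which does not depend on the length of the circle.

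Curvature or a potential generally destroys this splitting. For such operators one has subelliptic estimates and a cusp containing the spectrum \cite{EH,HN,Lebeau,BL,NSW}, and in Euclidean space estimates on the number of eigenvalues \cite{ABL}; see \cite{Villani} for a recent account. These results leave open whether the eigenfunctions span. The criteria of Keldysh and Lidskii \cite[Sec.~XI.9]{DS} require essentially a trace-class resolvent when the numerical range is a half-plane, whereas already on the circle there are about $r^{3/2}$ eigenvalues of modulus at most $r$. We know of no completeness theorem for \eqref{eq:L} outside the cases which symmetry reduces to perturbed harmonic oscillators.

We prove completeness for a generic potential on every $M$ as above. In Section \ref{s:sector} we bound the resolvent outside a sector of opening slightly more than $2\pi/3$. In Section \ref{s:main} we state the main result, Theorem \ref{thm:main}, and reduce it to a resolvent bound of order less than $3/2$ on large circles. In Section \ref{s:summary} we deduce this bound from Theorem \ref{thm:nondeg}, which says that every quasimode responds to some change of the potential. The proof of that theorem is the main part of the work and is postponed to Sections \ref{s:osc}--\ref{s:descent}. A smoothing estimate is proved in Appendix \ref{app:smoothing}.

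Several ideas come from elsewhere. Generic simplicity for self-adjoint elliptic operators is classical \cite{Uhlenbeck}. Lifting small singular values by a random potential, with the help of a symmetry of the operator, is due to Hager and Sj\"ostrand \cite{Hager,Sjostrand}. Their potentials depend on all the variables, while ours depends on only half of them. Complex dilations go back to \cite{AC}, and complex deformations of the Euclidean Kramers--Fokker--Planck operator are used in \cite{Wang}. We also use the parameter trick of \cite{Angenent,EPS} and Lidskii's summation method \cite{Lidskii}.

\begin{remark}
An unmarked norm is that of $L^2(TM)$ or the corresponding operator norm, and $\Sigma\subset TM$ is the unit sphere bundle. The letters $C,c$ denote positive constants which may change from line to line. Appendix \ref{app:symbols} lists the recurring symbols.
\end{remark}

\section{Complex time and the resolvent outside a sector}\label{s:sector}

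Cover $M$ by finitely many analytic charts $\Omega_1,\Omega_2,\dots$, each with an analytic orthonormal frame, both extending beyond $\overline{\Omega}_\nu$. In a chart, $y\in\R^n$ denotes the components of the velocity in the frame. Let $|u|_j$ be the supremum, over the charts, of $\langle y\rangle^{l}|\partial_{x,y}^au|$ for $l+|a|\leq j$. Let $\Sch$ be the space on which all these norms are finite.

We take the following from Nier, Sang, and White \cite[Secs.~1.3, 3, 7]{NSW}, who refine \cite{Lebeau}. Let $\Delta_{\rm hor}$ be the horizontal Laplacian, $H=(C-\Delta_{\rm hor}+C(-\Delta_y+|y|^2)^2)^{1/2}$, and $\|u\|_s=\|H^su\|$. These are Sobolev norms in which horizontal derivatives have order $1$, and $y$ and $\partial_y$ have order $\frac12$. For each $s\geq0$, the operator $L_V$ plus a constant is essentially maximal accretive on $\Sch$ for $\|\cdot\|_s$, and
\[
\|u\|_{s+2/3}\leq C_s(\|L_0u\|_s+\|u\|_s).
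\]
For a suitable $m_s$ we have $\|\nabla V\cdot\nabla_yu\|_s\leq C_s\|V\|_{C^{m_s}}\|u\|_{s+1/2}$. Interpolation therefore gives
\begin{equation}\label{eq:sub}
\|u\|_{s+2/3}\leq C_s\|(L_V-z)u\|_s+C_s(1+|z|+\|V\|_{C^{m_s}})^{C_s}\|u\|.
\end{equation}
Since $\rmRe\langle L_Vu,u\rangle=\|\nabla_yu\|^2+\|yu\|^2\geq n\|u\|^2$, the inverse $L_V^{-1}$ exists and is norm-analytic in $V\in C^1$. Both $L_V^{-1}$ and $\ee^{-tL_V}$ preserve $\Sch$, and $(L_V-z)u\in\Sch$ implies $u\in\Sch$. The operator $H^{-1}$ is in a Schatten class. Hence so is $L_V^{-1}$, uniformly for $V$ bounded in $C^1$.

The operators $L_V$ and $H$ are symmetric for the bilinear form
\[
[u,v]=\int_{TM}u(x,-y)v(x,y)\,\dd x\,\dd y,
\]
and the reflection $y\mapsto-y$ conjugates $L_V$ to $L_V^*$. Let $\mathcal E$ be the space with norm $(\|\nabla_yu\|^2+\|yu\|^2)^{1/2}$, and let $\mathcal E'$ be its dual.

\begin{lemma}\label{lem:evol}
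Let $G(\tau):\mathcal E\to\mathcal E'$, $0\leq\tau\leq\ell$, be a bounded measurable family with $\rmRe\langle Gw,w\rangle\geq c\|w\|_{\mathcal E}^2-\mu\|w\|^2$, where $\mu\geq0$. Then $w'+Yw+Gw=F$, $w(0)=f$, has a unique solution in $C([0,\ell];L^2)\cap L^2([0,\ell];\mathcal E)$, and
\[
\|w(\ell)\|\leq\ee^{\mu\ell}\big(\|f\|+c^{-1/2}\|F\|_{L^2([0,\ell];\mathcal E')}\big).
\]
The solution operator depends holomorphically on $G$.
\end{lemma}

\begin{proof}
For $G_0=-\Delta_y+|y|^2$, use Duhamel's formula for $\ee^{-\tau L_0}$ and the energy identity, first for data in $\Sch$ and then by density. In general we read the equation as $w'+L_0w=F+(G_0-G)w$ in this sense. The energy identity, in which $Y$ does not appear, gives a priori estimates uniformly on the segment from $G_0$ to $G$. The method of continuity gives existence, and a Neumann series gives holomorphy.
\end{proof}

\begin{proposition}\label{prop:sector}
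Let $0<\theta_0<\pi/6$. There is $T\geq1$, depending only on $\theta_0$, such that the following hold for every $V$, with $C$ depending on $V$ and $\theta_0$.
\begin{enumerate}[(a)]
\item If $0<|\theta|\leq\theta_0$ and $\rmRe(\ee^{\ii\theta}z)\leq-C$, then $\|(L_V-z)^{-1}\|\leq C\ee^{T|\theta|(\rmRe z)_+}$.
\item The bounded operator $f\mapsto(\ee^{-TL_V}f)(x,y/\omega)$ extends holomorphically from real $\omega$ near $1$ to a neighborhood of the arc $\{\ee^{\ii\theta}:|\theta|\leq\theta_0\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda(\tau)>0$ be Lipschitz with $\lambda(0)=1$, and put $t(\tau)=\int_0^\tau\lambda$. Then $w(\tau)=(\ee^{-t(\tau)L_V}f)(x,y/\lambda(\tau))$ solves $w'+Yw+Gw=0$ with
\[
G=-\lambda^3\Delta_y+\lambda^{-1}|y|^2-\lambda^2\nabla V\cdot\nabla_y+(\lambda'/\lambda)\,y\cdot\nabla_y.
\]
Fix a compact convex neighborhood $\mathcal C$ of the arc inside $\{|\arg\lambda|<\pi/6\}$. There is $\delta=\delta(\mathcal C)>0$ such that Lemma \ref{lem:evol} applies to every complex $\lambda(\tau)\in\mathcal C$ with $|\lambda'|\leq\delta$, with $\mu$ depending only on $\mathcal C$ and $V$. We take $\lambda=1+(\omega-1)a(\tau)$ with $a$ real.

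For (b), choose $a$ with $a(0)=0$, $a(T)=1$, $\int_0^Ta=0$, and $a\leq1$. If $T$ is large, $|a'|$ and the negative part of $a$ can be made as small as we like. Then $t(T)=T$ and $\lambda(T)=\omega$, so the lemma gives the extension.

For (a), restrict to $\omega\in\mathcal C$ with $|\omega-1|<2|\theta|$. Set $h=2|\theta|/\delta$ and $a(\tau)=\min\{1,\tau/h,(\ell-\tau)/h\}$ on $[0,\ell]$. The solution operator $U_\omega(\ell)$ at time $\ell$ has norm at most $\ee^{\mu\ell}$. For real $\omega$ it equals $\ee^{-t_\omega(\ell)L_V}$, where $t_\omega(0)=0$ and $t_\omega'(\ell)=1+(\omega-1)\min\{1,\ell/2h\}$. The integral
\[
\int_0^\infty\ee^{zt_\omega(\ell)}U_\omega(\ell)\,t_\omega'(\ell)\,\dd\ell
\]
is holomorphic where $\rmRe(\omega z)<-\mu$. It inverts $L_V-z$ for real $\omega$, hence for all $\omega$. Take $\omega=\ee^{\ii\theta}$ and $\rmRe(\omega z)\leq-\mu-1$. Then $\rmRe(zt_\omega')$ is at most $(\rmRe z)_+$ for $\ell\leq2h$, and at most $-\mu-1$ afterwards. This proves (a) if $T\geq4/\delta$.
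\end{proof}

\section{Completeness and expansion in eigenfunctions}\label{s:main}

Let $\Pi_\lambda$ be the spectral projection of $L_V$ at an eigenvalue $\lambda$.

\begin{theorem}\label{thm:main}
Fix $\frac{10}{7}<\kappa<\alpha<\frac32$. There is a dense $G_\delta$ set $\mathcal G\subset C^\infty(M;\R)$ such that the following hold for every $V\in\mathcal G$.
\begin{enumerate}[(a)]
\item Every eigenvalue of $L_V$ is algebraically simple.
\item The eigenfunctions of $L_V$ span a dense subspace of $L^2(TM)$.
\item There are $r_j\to\infty$ such that, with $s_j=r_j^{(\kappa-\alpha)/2}\to0$,
\[
\ee^{-tL_V}=\lim_{j\to\infty}\sum_{|\lambda|<r_j}\ee^{-t\lambda-s_j\lambda^\alpha}\,\Pi_\lambda
\]
in operator norm for all $t\geq T$. The time $T$ depends only on $\alpha$.
\end{enumerate}
\end{theorem}

The Schatten class of $L_V^{-1}$ bounds the resolvent on suitable circles by $\exp(r^p)$, where $p$ grows with the dimension. The sector in Proposition \ref{prop:sector} calls for an exponent below $3/2$. The next theorem, proved in Section \ref{s:summary}, supplies one.

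\begin{theorem}\label{thm:resolvent}
Let $\kappa>\frac{10}7$. For $V$ in a dense $G_\delta$ subset of $C^\infty(M;\R)$, all eigenvalues of $L_V$ are algebraically simple and there are $r_j\to\infty$ with
\begin{equation}\label{eq:circles}
\sup_{|z|=r_j}\|(L_V-z)^{-1}\|<\exp(r_j^\kappa).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $V$ as in Theorem \ref{thm:resolvent}. Choose $\frac\pi3<\varphi<\frac{\pi}{2\alpha}$ and $\frac\pi2-\varphi<\theta_0<\frac\pi6$, and let $T$ be given by Proposition \ref{prop:sector}. For large $|z|$,
\begin{equation}\label{eq:outside}
\|(L_V-z)^{-1}\|\leq C\ee^{T\theta_0(\rmRe z)_+},\qquad|\arg z|\geq\varphi.
\end{equation}

Suppose that $\Pi_\lambda f=0$ for all $\lambda$, so that $F(z)=(L_V-z)^{-1}f$ is entire. In the sector $|\arg z|\leq\varphi$, the function $\ee^{-Tz-\eps z^\alpha}F(z)$ is bounded on the boundary uniformly in $\eps>0$, and it tends to zero on the arcs $|z|=r_j$. By the maximum principle $\ee^{-Tz}F(z)$ is bounded there, so $F$ has exponential type.

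For small $\theta>0$, Proposition \ref{prop:sector} gives $\|F(z)\|\leq C_\theta\ee^{T\theta(\rmRe z)_+}$ when $|\arg z|\geq(\pi-\theta)/2$. The remaining sector has opening less than $\pi$, so the Phragm\'en--Lindel\"of theorem extends this bound to it. Thus $F$ has minimal type. It is bounded on the imaginary axis, hence constant, and it tends to zero at $-\infty$. Therefore $f=0$. This proves (b) for $L_V^*$, and so for $L_V$.

Let $\Gamma$ be a positively oriented contour around the spectrum which lies in $\{\rmRe z>0\}$ and agrees with the rays $\arg z=\pm\varphi$ for large $|z|$. By \eqref{eq:outside}, for $t\geq T$ the Laplace inversion formula on the domain of $L_V^2$ can be deformed to
\[
\ee^{-tL_V}=\frac1{2\pi\ii}\int_\Gamma\ee^{-tz}(z-L_V)^{-1}\,\dd z,
\]
which converges in norm. By dominated convergence, inserting $\ee^{-s_jz^\alpha}$ and restricting to $|z|\leq r_j$ changes the integral by $o(1)$. The arc which closes the contour contributes at most $r_j\exp(r_j^\kappa-cs_jr_j^\alpha)=o(1)$. Taking residues gives (c).
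\end{proof}

Since $\Pi_\lambda\ee^{-tL_V}f=\ee^{-t\lambda}\Pi_\lambda f$, no solution decays faster than every exponential.

\begin{corollary}
If $V\in\mathcal G$ and $f\neq0$, there are $c,C>0$ such that $\|\ee^{-tL_V}f\|\geq c\,\ee^{-Ct}$ for all $t\geq0$.
\end{corollary}

\begin{remark}
We do not prove completeness for any prescribed potential, such as $V=0$ on a curved manifold. We also do not know whether the factors $\ee^{-s_j\lambda^\alpha}$ in (c) can be removed, as they can in the model of \cite{MSV}.
\end{remark}

\section{Results and summary of perturbing the potential}\label{s:summary}

\subsection{Results}

Changing $V$ to $V+W$ changes $[u,L_Vu]$ by
\begin{equation}\label{eq:variation}
-[u,\nabla W\cdot\nabla_yu]=\int_MW\,\Phi_0(u)\,\dd x,\qquad
\Phi_0(u)=\operatorname{div}_x\int u(x,-y)\nabla_yu(x,y)\,\dd y.
\end{equation}
We compare $\Phi_0(u)$ with some functions on the orthonormal frame bundle. Given a frame at $x$, let $\partial_1,\dots,\partial_n$ be the corresponding derivatives in $y$, and put $U=\partial_1u(x,\cdot)$. For $1\leq j\leq n$, write $y=(y',y'')\in\R^j\times\R^{n-j}$ and set
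\begin{equation}\label{eq:Phi}
\Phi_j(u)=\partial_2\cdots\partial_j\Big|_{y'=0}\int U(y',-y'')\,U(y',y'')\,\dd y'',\qquad\Phi_{n+1}(u)=U(0).
\end{equation}
There is no derivative in front of the integral when $j=1$, and no integral when $j=n$. From now on we fix $s$ with $|u|_{3n+3}\leq C\|u\|_s$. Each $\Phi_j$ is then a bounded quadratic or linear map from $\|\cdot\|_s$ to Lipschitz functions.

\begin{definition}\label{def:nondeg}
Let $\mathcal D_r=\{z:|z|\leq r,\ |z^2-n^2|\geq1/r\}$. For a given $r$, the potential $V$ is \emph{$\eps$-nondegenerate for $\Phi_j$} if
\[
\|(L_V-z)u\|_s+\sup|\Phi_j(u)|\geq\eps
\]
for all $z\in\mathcal D_r$ and all $u\in\Sch$ with $\|u\|=1$.
\end{definition}

The value $z=n$ must be excluded, since it is an eigenvalue for every $V$. Indeed, if $L_Vu=nu$, taking real parts gives $u=a(x)\ee^{-|y|^2/2}$, and the equation becomes $\dd a+a\,\dd V=0$. The eigenfunction $u=\ee^{-V-|y|^2/2}$ has $[u,u]\neq0$, so this eigenvalue is algebraically simple.

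\begin{theorem}\label{thm:nondeg}
Let $V_*$ be real-analytic, $m\geq m_s$, and $\frac{10}7<\beta<\frac32$. There is $C$ such that, for all large $r$, some smooth $V$ with $\|V-V_*\|_{C^m}\leq1/r$ is $\eps$-nondegenerate for $\Phi_0$ with $\eps=\exp(-Cr^\beta\log r)$.
\end{theorem}

\subsection{Strategy}

Adding $\sigma\ee^{\ii k\cdot x}$ to the potential adds a term $\sigma\ee^{\ii k\cdot x}g_k$ to a quasimode $u$, where $g_k$ solves a complex Airy equation in $y$. If $\Phi_j$ nearly vanishes on the new quasimode, then so does its component of frequency $k$ (Section \ref{s:osc}).

For large $k$, the difference $g_k-g_{-k}$ concentrates on the velocities tangent to the level sets of $k\cdot x$, as in the Landau resonance of plasma physics. This removes one integration and turns $\Phi_j$ into $\Phi_{j+1}$. After $n+1$ steps, only $\nabla_yu(x,0)$ remains (Section \ref{s:descent}).

The full expansion of $\nabla_yg_k(x,0)$ in powers of $|k|^{-1/3}$ is triangular in the Taylor coefficients of $u$ at $y=0$. We invert it up to degree about $r^\beta$. Proposition \ref{prop:sector}(b) then prevents $u$ from vanishing to such a high order (Section \ref{s:taylor}). The potential is built in the opposite order, starting from $\Phi_{n+1}$.

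\subsection{Small singular values}

We pass from nondegeneracy to invertibility in a finite-dimensional subspace of $L^2(TM)$.

\begin{lemma}\label{lem:matrix}
Let $N$ be large. Let $E_0,\dots,E_{N'}$, $N'\leq N$, be operators of norm at most $N$ on a space of dimension at most $N$, symmetric for $[\cdot,\cdot]$. Suppose that
\begin{equation}\label{eq:matrix}
\|E_0v\|+\max_{j\geq1}|[v,E_jv]|\geq1/N\qquad\text{whenever }\|v\|=1.
\end{equation}
If the $\omega_j$ are independent and uniform in $[-N^{-20},N^{-20}]$, then the least singular value of $E_0+\sum\omega_jE_j$ is less than $N^{-35}$ with probability at most $1/N$.
\end{lemma}

\begin{proof}
Adding an arbitrarily small multiple of the identity to $E_0$, we may assume that $G=(E_0+\sum\omega_jE_j)^{-1}$ exists almost surely. Suppose $\|Gf\|=\|G\|>N^{35}$ with $\|f\|=1$. Then $v=Gf/\|G\|$ has $\|E_0v\|\leq2N^{-18}$, so $|[v,E_jv]|\geq1/(2N)$ for some $j$. Since $[f,\partial_{\omega_j}Gf]=-[Gf,E_jGf]$, we get $\|\partial_{\omega_j}G\|\geq\|G\|^2/(2N)$.

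Thus some entry $G_{ab}$, in a fixed orthonormal basis, has $|\partial_{\omega_j}G_{ab}|>\frac12N^{33}|G_{ab}|$. This entry is a nonzero rational function of $\omega_j$ with at most $2N$ zeros and poles, so $\omega_j$ lies within $4N^{-32}$ of one of them. Conditionally on the other variables, this has probability at most $8N^{-11}$. There are at most $N^3$ choices of $(j,a,b)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:resolvent}}

For each integer $l$, consider two conditions on $V$. The first is that \eqref{eq:circles} holds on some circle of radius at least $l$. The second is that all eigenvalues of modulus at most $l$ are algebraically simple. Both conditions are open, so by Baire's theorem it suffices to show that they are dense. Recall that analytic functions are dense in $C^\infty(M;\R)$.

\emph{The resolvent bound.} Take $V$ and $\eps$ from Theorem \ref{thm:nondeg} with $\beta<\kappa$, and let $r/2\leq|z|\leq r$. If $\|u\|=1$ and $\|(L_V-z)u\|_s\leq\eps/2$, then $\sup|\Phi_0(u)|\geq\eps/2$. By \eqref{eq:sub}, $\Phi_0(u)$ has Lipschitz constant at most $r^C$. Hence there are at most $\eps^{-C}$ real bump functions $W_j$, independent of $u$ and $z$, with $\|W_j\|_{C^m}\leq1$ and
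\begin{equation}\label{eq:bumps}
\max_j\Big|\int_MW_j\Phi_0(u)\Big|\geq\eps^C
\end{equation}
for all such $u$.

For $|\omega|_1\leq1$, put $V_\omega=V+\sum\omega_jW_j$ and $X(\omega)=1-zL_{V_\omega}^{-1}$. The projection $\Pi=1_{[0,r^2]}(H)$ has rank at most $r^C$, and $\|(1-\Pi)zL_{V_\omega}^{-1}\|\leq\frac12$ by \eqref{eq:sub}. So for $v\in\operatorname{Ran}\Pi$ there is a unique $w$ with $\Pi w=v$ and $X(\omega)w\in\operatorname{Ran}\Pi$. Define $E(\omega)v=X(\omega)w$. This Schur complement is symmetric, its derivatives of order at most two are bounded by $r^C$, and
\[
\|(L_{V_\omega}-z)^{-1}\|\leq r^C(1+\|E(\omega)^{-1}\|).
\]
Let $E_0=E(0)$ and $E_j=\partial_{\omega_j}E(0)$. At $\omega=0$, the function $u=zL_V^{-1}w=w-E_0v$ satisfies
\[
(L_V-z)u=zE_0v\in\operatorname{Ran}\Pi,\qquad[v,E_jv]=[w,\partial_{\omega_j}X\,w]=\frac1z\int_MW_j\Phi_0(u).
\]
We have $\|w\|\geq\|v\|$, and $\|\cdot\|_s\leq r^{2s}\|\cdot\|$ on $\operatorname{Ran}\Pi$. So \eqref{eq:bumps} gives the hypotheses of Lemma \ref{lem:matrix} with $N=\eps^{-C}\geq\ee^r$. On the cube in that lemma, $E(\omega)$ differs from $E_0+\sum\omega_jE_j$ by at most $N^{-37}$. By Fubini's theorem, there is $\omega$ in the cube such that $\|(L_{V_\omega}-z)^{-1}\|\leq N^{37}$ on the annulus, outside a set of area at most $\pi r^2/N$.

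Let $p$ be an integer for which $L_{V_\omega}^{-1}$ is uniformly in the $p$-th Schatten class. There are at most $Cr^p$ eigenvalues of modulus at most $2r$. Carleman's inequality \cite[Sec.~XI.9]{DS} states that
\[
\big\|{\det}_p(1-zL_{V_\omega}^{-1})\,(1-zL_{V_\omega}^{-1})^{-1}\big\|\leq C\ee^{C|z|^p}.
\]
With the product formula for ${\det}_p$, it gives $\log\|(L_{V_\omega}-z)^{-1}\|\leq r^{p+1}$ whenever $|z|\leq r$ and $z$ is at distance at least $r^{-p-1}$ from the spectrum.

Choose a circle of radius $r'\in[0.6r,0.9r]$ at distance at least $2r^{-p-1}$ from the spectrum. On that circle, the sub-mean value inequality on discs of radius $r^{-p-1}$ gives
\[
\log\|(L_{V_\omega}-z)^{-1}\|\leq37\log N+r^{3p+5}/N<(r')^\kappa
\]
for large $r$. Since $\|V_\omega-V_*\|_{C^m}\leq2/r$ and $m$ is arbitrary, the first condition is dense.

\emph{Simplicity.} Take an open set of potentials. Shrink it so that a fixed circle of radius greater than $l$ avoids the spectrum, and so that a fixed disc around $n$ contains no other eigenvalue. Shrink it again so that the number of distinct eigenvalues inside the circle is maximal, and then so that the sum of their geometric multiplicities is minimal. These eigenvalues and their eigenspaces now depend smoothly on $V$. By Theorem \ref{thm:nondeg}, the set contains a $V$ for which $\Phi_0(u)\neq0$ for every eigenfunction $u$ whose eigenvalue $\lambda\neq n$ lies inside the circle.

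If such a $\lambda$ were not algebraically simple, it would have an eigenfunction with $[u,u]=0$. This is clear if the eigenspace has dimension at least two, and otherwise it follows from $u\in\operatorname{Ran}(L_V-\lambda)$. Differentiate the eigenvalue equation in a direction $W$ and pair it with $u$. We get $\int W\Phi_0(u)=\dot\lambda\,[u,u]=0$ for all $W$, a contradiction. \qed

\section{Quasimodes for an oscillating potential}\label{s:osc}

We begin the proof of Theorem \ref{thm:nondeg}. Fix $V_*,m,\beta$, and let $r$ be large. Let $J$ and $B\geq r+J^6$ be integers, and put $q=40J$.

\begin{definition}\label{def:regular}
A potential $V$ with $\|V-V_*\|_{C^m}\leq1$ is \emph{$(J,B)$-regular} if $\|V\|_{C^j}\leq B^j$ for $1\leq j\leq q$, and if for each $z\in\mathcal D_r$ there is an operator $S$ on $\Sch$, commuting with $L_V$, such that
\[
|Su|_q\leq B^q\|u\|,\qquad\|u-Su\|_{s+1/2}\leq B^q\|(L_V-z)u\|_s.
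\]
\end{definition}

Given a large constant $A$, set
\[
\Lambda=B^A,\qquad\sigma=\Lambda^{-J}.
\]
We write $a\lesssim b$ for $|a|\leq B^{CJ}b$. Here and in the rest of this section, $C$ is independent of $r,z,J,B,A$. Any factor $B^{CJ}\Lambda^C$ is at most $\sigma^{-1/100}$ once $J$ and $A$ are large.

Choose real cutoffs $\chi_\nu\in C_c^\infty(\Omega_\nu)$ of Gevrey class $2$ such that the interiors $\Omega_\nu'$ of $\{\chi_\nu=1\}$ cover $M$. Using the coordinates of $\Omega_\nu$ in the $\nu$-th term, define the real function
\begin{equation}\label{eq:W}
W=\sigma\sum_\nu\sum_{k\in\mathcal K_\nu}\chi_\nu(x)\ee^{\ii k\cdot x},\qquad
\mathcal K_\nu=\{\Lambda B^{3\nu}a:a\in\mathbb Z^n,\ 0<|a|\leq B^2\}.
\end{equation}
For large $J$ and $A$ we have $\|W\|_{C^m}\leq\sigma^{0.99}$.

Let $V$ be $(J,B)$-regular, let $k\in\mathcal K_\nu$, and let $\xi(x)$ be the gradient of $k\cdot x$. For a point $x_0\in\Omega_\nu$ put $\rho=|\xi(x_0)|^{-1/3}$, so that $c\Lambda\leq\rho^{-3}\leq B^C\Lambda$. Then $\ee^{-\ii k\cdot x}(L_V-z)\ee^{\ii k\cdot x}=K+P$, where $K=-\Delta_y+\ii\xi(x)\cdot y$ and $P=Q_1+\dots+Q_4$ with
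\begin{equation}\label{eq:Q}
Q_1=-\nabla V\cdot\nabla_y,\qquad Q_2=-z,\qquad Q_3=Y,\qquad Q_4=|y|^2.
\end{equation}
The operator $Q_i$ raises homogeneity in $y$ by $i-2$. It has order at most one, and its coefficients have degree at most two in $y$.

The semigroup of the complex Airy operator $K$ is
\begin{equation}\label{eq:airy}
\ee^{-tK}h(y)=\frac{\ee^{-t^3|\xi|^2/12}}{(4\pi t)^{n/2}}\int\ee^{-|y-\tilde y|^2/4t-\ii t\xi\cdot(y+\tilde y)/2}\,h(\tilde y)\,\dd\tilde y.
\end{equation}
So $K^{-1}=\int_0^\infty\ee^{-tK}\dd t$ inverts $K$ on functions with polynomially bounded derivatives. For a differential operator $Q$ with coefficients polynomial in $y$, we have $Q\ee^{-tK}=\ee^{-tK}Q(t)$, where $Q(t)$ is obtained by substituting
\begin{gather*}
y(t)=y-2t\nabla_y+\ii t^2\xi,\qquad\nabla_y(t)=\nabla_y-\ii t\xi,\\
\partial_x(t)=\partial_x-\ii(\partial_x\xi)\cdot(ty-t^2\nabla_y+\ii t^3\xi/3).
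\end{gather*}
Consequently
\begin{equation}\label{eq:dyson}
QK^{-1}(PK^{-1})^ph=\int_{0<t_1<\dots<t_p<t}\ee^{-tK}Q(t)P(t_p)\cdots P(t_1)h\,\dd t_1\cdots\dd t_p\,\dd t.
\end{equation}

Given $u$ with $|u|_q\leq B^q$, define
\begin{equation}\label{eq:g}
F_k=(\ii\chi_\nu\xi+\nabla\chi_\nu)\cdot\nabla_yu,\qquad g_k=\sum_{p<J}K^{-1}(-PK^{-1})^pF_k.
\end{equation}
Then $\nabla W\cdot\nabla_yu=\sigma\sum\ee^{\ii k\cdot x}F_k$ and $(K+P)g_k=F_k-(-PK^{-1})^JF_k$.

Substitute $t=\rho^2\tau$ in \eqref{eq:dyson}. The coefficients of $y(t)$, $\rho\nabla_y(t)$, $\rho\partial_x(t)$, and hence $\rho P(t)$, are polynomials in $\tau$ with bounds independent of $\rho$. Each integration contributes $\rho^2$, and $\ee^{-tK}$ has norm at most $\ee^{-c\tau^3}$ on $L^\infty$. Leibniz's rule and the integrals in $\tau$ cost at most $B^{CJ}$. Thus, in the chart $\Omega_\nu$, for $p\leq J$ and $j\leq30J$,
\begin{equation}\label{eq:gbounds}
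|K^{-1}(PK^{-1})^pF_k|_j\lesssim\rho^{p-1-j},\qquad|(PK^{-1})^pF_k|_j\lesssim\rho^{p-3-j}.
\end{equation}

\begin{lemma}\label{lem:osc}
Let $V$ be $(J,B)$-regular, with $J$ and $A$ sufficiently large, and let $\Phi$ be one of $\Phi_0,\dots,\Phi_{n+1}$. Suppose that $z\in\mathcal D_r$, $v\in\Sch$, $\|v\|=1$, and
\begin{equation}\label{eq:bad}
\|(L_{V+W}-z)v\|_s+\sup|\Phi(v)|\leq\sigma^2.
\end{equation}
Then $u=Sv$ satisfies $\|u\|_s\leq r^C$ and
\begin{equation}\label{eq:close}
\|(L_V-z)v\|_s+\|u-v\|_{s+1/2}+|(L_V-z)u|_q\leq\sigma^{0.9}.
\end{equation}
With $c_0=1/(20n+40)$ and $\Phi'$ the differential of $\Phi$, we have for every $k$
\begin{equation}\label{eq:sideband}
\sup|\Phi'(u)(\ee^{\ii k\cdot x}g_k)|\leq\sigma^{c_0}.
\end{equation}
\end{lemma}

\begin{proof}
Applying \eqref{eq:sub} to $V+W$ gives $\|v\|_{s+1/2}\leq r^C$. The bound on $W$ and Definition \ref{def:regular} then give \eqref{eq:close}, and so $\|u\|_s\leq r^C$. Let $w=v-\sigma\sum\ee^{\ii k\cdot x}g_k$. By \eqref{eq:gbounds}, $\|w-v\|_s\leq\sigma^{0.9}$. Moreover
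\[
(L_V-z)w=(L_{V+W}-z)v+\nabla W\cdot\nabla_y(v-u)+\sigma\sum\ee^{\ii k\cdot x}(-PK^{-1})^JF_k.
\]
As $\rho^J\lesssim\sigma^{1/3}$, we get $\|(L_V-z)w\|_s\leq\sigma^{1.3}$. Therefore $\|w-Sw\|_s\leq\sigma^{1.25}$, while $|Sw|_q\lesssim1$.

Write $\Phi'(u)(\ee^{\ii k\cdot x}g_k)=\ee^{\ii k\cdot x}b_k$. Expanding $\Phi(v)$ around $Sw$ gives
\begin{equation}\label{eq:frequencies}
\Big|\Phi(Sw)+\sigma\sum\ee^{\ii k\cdot x}b_k\Big|\leq\sigma^{1.2}.
\end{equation}
Fix $k\in\mathcal K_\nu$ and a frame which is constant in the trivialization over $\Omega_\nu$. Integrate the expression in \eqref{eq:frequencies} against $\ee^{-\ii k\cdot x}\overline{b_k}$, which has compact support in $\Omega_\nu$.

Apart from $\sigma\int|b_k|^2$, each term has a phase whose gradient is at least $c\Lambda$. Indeed, either the phase is linear, or it involves two charts and one frequency exceeds the other by a factor at least $B$. After a change of chart, $\partial_x$ is a combination of $\partial_x$ and $y\partial_y$. So by \eqref{eq:gbounds} the derivatives of order $j\leq10J$ of the amplitudes are $\lesssim\Lambda^{C+3j/4}$. After $10J$ integrations by parts, these terms are $\lesssim\Lambda^C\sigma^{5/2}$.

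It follows that $\int|b_k|^2\leq\sigma^{0.1}$. Since $\|b_k\|_{C^1}\lesssim\Lambda^C$, the inequality $\sup|b_k|^{n+2}\leq C\|b_k\|_{C^1}^n\int|b_k|^2$ gives \eqref{eq:sideband}.
\end{proof}

\section{Applying oscillations to the Taylor series at zero velocity}\label{s:taylor}

Since $\beta>\frac{10}7$, we can fix $0<\theta_1<\theta_0<\frac\pi6$ such that $b=\pi/(2\theta_1)$ satisfies
\begin{equation}\label{eq:exponent}
\beta+b\Big(\frac\beta4-\frac12\Big)>1.
\end{equation}
Take $T$ from Proposition \ref{prop:sector}. In this section $V=V_*$, $J=\lceil r^\beta\rceil$, and $S=\ee^{T(z-L_V)}$. Both
\[
u-Su=\int_0^T\ee^{t(z-L_V)}(L_V-z)u\,\dd t\quad\text{and}\quad(L_V-z)(u-Su)=(1-S)(L_V-z)u
\]
have $\|\cdot\|_s$ norm at most $C\ee^{Tr}\|(L_V-z)u\|_s$. By \eqref{eq:sub} and Proposition \ref{prop:smoothing}, $V_*$ is therefore $(J,B)$-regular with $B=\lceil r^C\rceil$.

\begin{proposition}\label{prop:first}
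If $A$ is fixed sufficiently large, then for all large $r$ the potential $V_*+W$ is $\sigma^2$-nondegenerate for $\Phi_{n+1}$.
\end{proposition}

Suppose instead that \eqref{eq:bad} holds for $\Phi_{n+1}$, and let $u=Sv$ and $f=(L_V-z)u$. Let $u_d$ and $f_d$ be their homogeneous Taylor terms of degree $d$ at $y=0$, and let $\|\cdot\|_\Sigma$ be the supremum over $\Sigma$. By \eqref{eq:Q},
\begin{equation}\label{eq:recursion}
\Delta_yu_d=\sum_{i=1}^4Q_iu_{d-i}-f_{d-2}.
\end{equation}
Put $D=\lfloor c_0J/2\rfloor$ and $\delta=\sigma^{c_0/2}$. By \eqref{eq:bad} and \eqref{eq:close}, $\|u_1\|_\Sigma\leq\delta$ and $\|\Delta_y^jf_d\|_\Sigma\leq\delta$ for $d\leq D$ and all $j$.

\begin{lemma}\label{lem:taylor}
There is $C'$, independent of $A$, such that $\|u_d\|_\Sigma\leq B^{C'(d+1)}\delta$ for $d\leq D$.
\end{lemma}

\begin{proof}
\emph{Step 1: the expansion.} Fix $x_0\in\Omega_\nu'$ and $a\in\mathbb Z^n$ with $0<|a|\leq B$. Consider $k=l\Lambda B^{3\nu}a$ for $l=1,\dots,J$. Then $\rho=l^{-1/3}\rho_1$, and $e(x)=\rho^3\xi(x)$ does not depend on $l$. As $a$ varies, the unit vectors $e=e(x_0)$ form a $C/B$-dense subset of the sphere, which we call the net.

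Put $K_e=-\Delta_y+\ii e(x)\cdot y$ and $P_\rho=\sum\rho^iQ_i$. Rescaling $y$ in \eqref{eq:g} gives
\[
\rho^3\nabla_yg_k(x_0,0)=\sum_{p<J}\Big[\nabla_yK_e^{-1}(-P_\rho K_e^{-1})^p\,\ii e\cdot\nabla_y\big(u(x,\rho y)\big)\Big](x_0,0).
\]
By \eqref{eq:airy} and \eqref{eq:dyson}, the right side is smooth in $\rho\in[0,1]$, and its $J$-th derivative is $\lesssim1$. Its Taylor coefficient of order $d<J$ is
\begin{equation}\label{eq:ad}
a_d=\sum(-1)^p\big[\nabla_yK_e^{-1}Q_{i_p}K_e^{-1}\cdots Q_{i_1}K_e^{-1}(\ii e\cdot\nabla_yu_{d-l})\big](x_0,0),
\end{equation}
summed over $p\geq0$ and $i_1,\dots,i_p$, where now $l=i_1+\dots+i_p\leq d$.

By \eqref{eq:sideband}, $\sum_{d<J}a_d\rho^d\lesssim\sigma^{c_0}$ at our $J$ values of $\rho$, which are at least $\rho_1/B$ apart. Lagrange interpolation gives $a_d\lesssim\rho_1^{-d}\sigma^{c_0}$. For $d\leq D$ we have $\rho_1^{-d}\leq\Lambda^{d/2}\leq\sigma^{-c_0/4}$, so for large $A$
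\begin{equation}\label{eq:adsmall}
|a_d|\leq\delta,\qquad d\leq D.
\end{equation}

\emph{Step 2: polynomials.} Let $\gamma_j=\int_0^\infty\tau^j\ee^{-\tau^3/3}\dd\tau$, so that $\gamma_{j+1}/\gamma_j$ is comparable to $(j+1)^{1/3}$. For a polynomial $h$, \eqref{eq:airy} gives, at $x_0$,
\begin{equation}\label{eq:poly}
(\ee^{-\tau K_e}h)(0)=\ee^{-\tau^3/3}\sum_j\frac{\tau^j}{j!}(\Delta_y^jh)(-\ii\tau^2e).
\end{equation}
Let $h$ be homogeneous of degree $d$, with $2\leq d\leq D$, and let $\nabla^\perp$ be the gradient on the unit sphere. Derivatives orthogonal to $e$ commute with $K_e$. So the term $j=0$ of \eqref{eq:poly} contributes
\begin{equation}\label{eq:diagonal}
\ii(-\ii)^{d-2}(d-1)\gamma_{2d-4}\nabla^\perp h(e)
\end{equation}
to the component of $\nabla_yK_e^{-1}(\ii e\cdot\nabla_yh)(0)$ orthogonal to $e$. The other terms contribute nothing to this component if $d\leq3$ or if $h$ is harmonic.

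By Markov's inequality, the second derivatives of $h$ on the sphere are at most $Cd^4\sup|h|$, and $d^4/B$ is small. Hence, if $n\geq2$, the oscillation of $h$ on the sphere is at most $C\max_{\rm net}|\nabla^\perp h|$. The mean of $\Delta_yh$ on the sphere is $d(d+n-2)$ times that of $h$. Therefore
\begin{equation}\label{eq:norming}
\sup_{|y|=1}|h|\leq C\max_{\rm net}|\nabla^\perp h|+\sup_{|y|=1}|\Delta_yh|.
\end{equation}
This also holds for $n=1$, with $\nabla^\perp=0$.

We need to control derivatives in $x$ as well. Let $h=\Delta_y^ju_d$ with $d\leq D$. Let $Z$ be a product of $l\leq CJ$ factors taken from $y_i$, $\partial_{y_i}$, $\partial_{x_i}$, $z$, and functions of $x$ with uniform analytic bounds. Then, for $|y|=1$,
\begin{equation}\label{eq:markov}
|Zh|\leq B^{Cl}(\|h\|_\Sigma+\delta).
\end{equation}
Indeed, by Proposition \ref{prop:smoothing}, on a cube of side $B^{-C}$ in $x$ the function $h$ and its derivatives of order at most $CJ$ are within $\ee^{-r^2}\leq\delta$ of those of its Taylor polynomial in $x$ of degree $\lceil r^2\rceil$. Now apply Markov's inequality in $x$ and in $y$.

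\emph{Step 3: the constant term.} Since $\nabla_yu_0=0$, the term $u_0$ does not occur in \eqref{eq:ad}. We recover it from $a_4$. Write $\approx$ for equality up to $B^C\delta$. By \eqref{eq:markov}, terms of $a_2,a_3,a_4$ containing $u_1$ are $\approx0$.

From $a_2\approx0$ and \eqref{eq:diagonal} we get $u_2\approx\mu_2|y|^2/2$ for a number $\mu_2$; this is automatic if $n=1$. Then $K_e^{-1}(\ii e\cdot\nabla_yu_2)\approx\mu_2$, which $Q_1$ annihilates. Thus $a_3\approx\nabla_yK_e^{-1}(\ii e\cdot\nabla_yu_3)(0)$. It follows that $u_3\approx0$: for $n\geq2$ we use \eqref{eq:diagonal} and oddness, and for $n=1$ we use $K_e^{-1}(\ii e\,\partial_yy^3)=3y$. Consequently
\[
a_4\approx\nabla_yK_e^{-1}(\ii e\cdot\nabla_yu_4+z\mu_2)(0).
\]
By \eqref{eq:recursion}, $u_4\approx\mu_4|y|^4/8+h$ with $h$ harmonic, where
\[
n\mu_2\approx-zu_0,\qquad(n+2)\mu_4=2u_0-z\mu_2.
\]
We have $K_e^{-1}(\ii e\cdot\nabla_y|y|^4/8)=|y|^2/2+nK_e^{-1}1$ and $\nabla_yK_e^{-1}1(0)=-\ii\gamma_1e$. So the component of $a_4$ orthogonal to $e$ gives $h\approx0$. The remaining component gives
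\[
0\approx n\mu_4+z\mu_2\approx\frac{2(n^2-z^2)}{n(n+2)}\,u_0.
\]
As $z\in\mathcal D_r$ and $x_0$ is arbitrary, $\|u_0\|_\Sigma\leq B^C\delta$.

\emph{Step 4: induction.} With $\Theta=B^{C'}$ and $C'$ large, we show by induction on $d\leq D$ that
\begin{equation}\label{eq:induction}
\|\Delta_y^ju_d\|_\Sigma\leq\Theta^{d+1-j/4}\delta,\qquad0\leq j\leq d/2.
\end{equation}
This is known for $d\leq1$. Let $d\geq2$, and first let $j\geq1$. Apply $\Delta_y^{j-1}$ to \eqref{eq:recursion}. Commuting it to the right of $Q_i$ removes at most two powers of $\Delta_y$ and introduces coefficients at most $j^2$. By \eqref{eq:markov} and the induction hypothesis, $\|\Delta_y^ju_d\|_\Sigma\leq B^C\Theta^{d-(j-3)/4}\delta$. This implies \eqref{eq:induction}.

For $j=0$, evaluate \eqref{eq:ad} by \eqref{eq:dyson} and \eqref{eq:poly}. Move $\ee^{\tau\Delta_y}$ to the right until it acts on $u_{d-l}$; this replaces each factor $y$ by $y+2\tau\nabla_y$. For given $l$ and $j$ we obtain at most $C^{l+1}$ terms, each a bounded multiple of
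\[
\int_0^\infty\ee^{-\tau^3/3}\tau^{i}\,(Z\Delta_y^ju_{d-l})(x_0,-\ii\tau^2e)\,\dd\tau.
\]
Here $i\leq C(l+j+1)$, and $Z$ is a product as in \eqref{eq:markov} of length at most $C(l+1)$. The polynomial $Z\Delta_y^ju_{d-l}$ is homogeneous, of a degree $d'$ with $|d'-d|\leq C(l+j+1)$. So the integral has modulus $\gamma_{i+2d'}|Z\Delta_y^ju_{d-l}(x_0,e)|$.

By \eqref{eq:markov} and the cases already proved, the terms with $(l,j)\neq(0,0)$ total at most
\[
\gamma_{2d}\sum_{(l,j)\neq(0,0)}B^{C(l+j)}\Theta^{d+1-l-j/4}\delta\leq\gamma_{2d}\Theta^{d+4/5}\delta.
\]
The term $(l,j)=(0,0)$ has orthogonal component \eqref{eq:diagonal} with $h=u_d$. By \eqref{eq:adsmall}, $|\nabla^\perp u_d|\leq B^C\Theta^{d+4/5}\delta$ on the net. Now \eqref{eq:norming} and the case $j=1$ give \eqref{eq:induction} for $j=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:first}]
By Proposition \ref{prop:smoothing}, $\|u_d\|_\Sigma\leq C\ee^{Tr}(Cd^{-1/4})^d$ for $d\geq1$. So
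\[
\psi(\zeta)=u(x,\zeta y)|_\Sigma=\sum_d\zeta^du_d
\]
is entire with values in $L^2(\Sigma)$. Let $R=cD^{1/4}$ with $c$ small. For $|\zeta|\leq R$, the terms with $d>D$ total at most $C\ee^{Tr-D}$. By Lemma \ref{lem:taylor}, the others total at most $B^{CJ}\delta$, which is at most $\ee^{-D}$ if $A$ is large. Hence
\[
\|\psi(\zeta)\|\leq\ee^{-D/2},\qquad|\zeta|\leq R.
\]

Proposition \ref{prop:sector}(b) gives $\int_0^\infty\|\psi(\ee^{\ii\theta}t)\|^2t^{n-1}\dd t\leq C\ee^{2Tr}$ for $|\theta|\leq\theta_0$. By the mean value property, $\|\psi(\zeta)\|\leq C\ee^{Tr}$ on $\{|\zeta|\geq R,\ |\arg\zeta|\leq\theta_1\}$. The harmonic function $\rmRe(R/\zeta)^b$ is at most one on this set and vanishes on its two rays. The maximum principle therefore gives
\[
\log\|\psi(\zeta)\|\leq Cr-\tfrac12D(R/\zeta)^b,\qquad\zeta\geq R.
\]

On the other hand, \eqref{eq:bad} gives $\|yv\|^2\leq r+1$. With \eqref{eq:close}, this shows that $\int_{|y|\leq2\sqrt r}|u|^2\geq\frac12$. So $\|\psi(\zeta)\|\geq r^{-n}$ for some $\zeta\in(0,2\sqrt r]$, and necessarily $\zeta>R$. We conclude that $D(R/\sqrt r)^b\leq Cr$. Since $D$ is comparable to $r^\beta$, this contradicts \eqref{eq:exponent}.
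\end{proof}

\section{From zero velocity to the first variation}\label{s:descent}

\begin{proposition}\label{prop:descent}
Let $0\leq j\leq n$ and $\eps\leq\ee^{-r}$. Suppose that $V$ is $\eps$-nondegenerate for $\Phi_{j+1}$, that $\|V-V_*\|_{C^m}\leq1$, and that $\|V\|_{C^l}\leq C_l\eps^{-l}$ for all $l$. For large $r$, there are $\eps'\in[\eps^C,\eps]$ and $W$ such that $V+W$ is $\eps'$-nondegenerate for $\Phi_j$, with $\|W\|_{C^m}\leq\eps$ and $\|W\|_{C^l}\leq C_l'(\eps')^{-l}$ for all $l$. The constants $C,C_l'$ do not depend on $r$ or $\eps$.
\end{proposition}

\begin{proof}
This time $J$ is a large constant. Take $S=(zL_V^{-1})^l$ with $l$ fixed and large, and note that $1-S=\sum_{i<l}(zL_V^{-1})^iL_V^{-1}(L_V-z)$. By \eqref{eq:sub}, $V$ is $(J,B)$-regular with $B=\lceil\eps^{-C}\rceil\geq\eps^{-3}$. Define $W$ by \eqref{eq:W}, and put $\eps'=\sigma^2$. We take $J\geq1/c_0$, and $A$ so large that quantities $\lesssim\rho$ are at most $1/B$. The bounds on $W$ are immediate.

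Suppose that \eqref{eq:bad} holds for $\Phi_j$, and let $u=Sv$. We will show that
\begin{equation}\label{eq:goal}
\sup|\Phi_{j+1}(u)|\leq r^CB^{-1/2}.
\end{equation}
By \eqref{eq:close}, $v$ then contradicts the nondegeneracy of $V$. Fix $x_0\in\Omega_\nu'$ and $k\in\mathcal K_\nu$. The vectors $e=\rho^3\xi(x_0)$ are again $C/B$-dense in the sphere.

\emph{The case $j<n$.} Take any frame at $x_0$ whose $(j+1)$-st vector is $e$. In the notation of \eqref{eq:Phi}, let
\[
\ell(h)=\begin{cases}\displaystyle\int U(-y)h(y)\,\dd y,&j=0,\\[2mm]
\displaystyle\partial_2\cdots\partial_j\Big|_{y'=0}\int U(y',-y'')\,\partial_1h(y',y'')\,\dd y'',&j\geq1.\end{cases}
\]
For $j\geq1$ we have $\Phi_j'(u)h=2\ell(h)$. For $j=0$, \eqref{eq:gbounds} gives
\[
\ee^{\mp\ii k\cdot x_0}\Phi_0'(u)(\ee^{\pm\ii k\cdot x}g_{\pm k})\mp2\ii\rho^{-3}\ell(g_{\pm k})\lesssim\rho^{-2}.
\]
In both cases, \eqref{eq:sideband} implies $\ell(g_{\pm k})\lesssim\rho$.

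We compute $\ell(g_{\pm k})$ by substituting $t=\rho^3\tau$ in \eqref{eq:dyson}. The coefficients of $P(t)$ are then polynomials of degree at most five in $\tau$, with bounds independent of $\rho$. For the frequency $\pm k$, the Fourier transform in $y$ of $\ee^{-tK}h$ is
\[
\exp\Big(-\rho^3\int_0^\tau|\eta\pm\tau'e|^2\,\dd\tau'\Big)\,\hat h(\eta\pm\tau e).
\]
On the Fourier side, $\ell$ is integration against a function which is polynomial in $\eta'$ and rapidly decreasing in $\eta''$. The vector $e$ lies in the $\eta''$ space. Hence, if $|h|_{20J}\lesssim1$,
\[
\ell(\ee^{-tK}h)\lesssim\langle\tau\rangle^{-10J},\qquad
\ell(\ee^{-tK}h)-\ell(\ee^{\mp\ii\tau y_{j+1}}h)\lesssim\rho^3\langle\tau\rangle^{-10J}.
\]
The $p$-th term of \eqref{eq:g} therefore contributes $\lesssim\rho^{3p}$, and
\[
\ell(g_{\pm k})\mp\ii\int_0^\infty\ell(\ee^{\mp\ii\tau y_{j+1}}\partial_{j+1}u)\,\dd\tau\lesssim\rho^3.
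\]
Subtracting the two relations gives $\ell(\delta_0(y_{j+1})\partial_{j+1}u)\lesssim\rho$, where $\delta_0$ is the Dirac mass. The left side equals $\Phi_1(u)$ if $j=0$, and $\frac12\Phi_{j+1}(u)$ if $j\geq1$. Our frames are $C/B$-dense and $\Phi_{j+1}(u)$ has Lipschitz constant at most $r^C$. This proves \eqref{eq:goal}.

\emph{The case $j=n$.} Take any frame at $x_0$, and write $e=(e_1,\dots,e_n)$ in it. By \eqref{eq:gbounds},
\[
\Phi_n'(u)g_k-2\,\partial_1u(x_0,0)\,\partial_1\cdots\partial_ng_k(x_0,0)\lesssim\rho^{-n}.
\]
Up to an error of the same size, only the term $p=0$ of \eqref{eq:g} matters. In that term we may replace each $\partial_i(t)$ by $-\ii t\xi_i$, and $F_k$ by its value at $y=0$. This gives
\[
\partial_1\cdots\partial_ng_k(x_0,0)-\ii(-\ii)^n\gamma_n\rho^{-n-1}\,e_1\cdots e_n\,(e\cdot\nabla_yu)(x_0,0)\lesssim\rho^{-n}.
\]
By \eqref{eq:sideband} and the density of the directions,
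\[
|e_1\cdots e_n\,\partial_1u(x_0,0)\,(e\cdot\nabla_yu)(x_0,0)|\leq r^C/B
\]
for every unit vector $e$. Using $e=n^{-1/2}(1,1,\dots,1)$ and $e=n^{-1/2}(1,-1,\dots,-1)$, we obtain $|\partial_1u(x_0,0)|^2\leq r^C/B$. This is \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
Proposition \ref{prop:first} gives a potential which is $\eps$-nondegenerate for $\Phi_{n+1}$, with $\eps=\sigma^2\in[\exp(-Cr^\beta\log r),\ee^{-r}]$. By \eqref{eq:W}, it is within $\ee^{-r}$ of $V_*$ in $C^m$, and its $C^l$ norm is at most $C_l\eps^{-l}$. Apply Proposition \ref{prop:descent} for $j=n,n-1,\dots,0$. Each step multiplies $\log(1/\eps)$ by a bounded factor and changes the potential by at most $\ee^{-r}$ in $C^m$.
\end{proof}

\appendix

\section{Smoothing for an analytic potential}\label{app:smoothing}

\begin{proposition}\label{prop:smoothing}
Let $V$ be real-analytic, and let $u=\ee^{-L_V}f$ with $\|f\|\leq1$. Then $|u|_j\leq(Cj)^{Cj}$ for $j\geq1$. Moreover $u$ is entire in $y$, and its Taylor terms satisfy $\sup_\Sigma|u_d|\leq C(Cd^{-1/4})^d$ for $d\geq1$.
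\end{proposition}

\begin{proof}
By density we may take $f\in\Sch$. Let $u(t)=\ee^{-tL_V}f$. Functions of $|y|$ commute with $Y$. So the energy identity, applied with bounded approximations of the weight, gives
\begin{equation}\label{eq:gauss}
\sup_{0\leq t\leq1}\|\ee^{t|y|^2/4}u(t)\|^2+\int_0^1\|\nabla_y(\ee^{t|y|^2/4}u(t))\|^2\,\dd t\leq C.
\end{equation}

In $\Omega_\nu$ we use the coordinate components $v$ of the velocity. Then $L_V-v\cdot\partial_x$ contains only derivatives in $v$, and its coefficients are analytic in $x$. Fix smooth functions $a_1,a_2$ which vanish on $(-\infty,-\frac12]$, with $a_1(\tau)=1$ and $a_2(\tau)=\tau$ near $0$. For an integer $p\geq4$, put $h=p^{-1/2}$. For small $\zeta=(\zeta_1,\zeta_2)\in\R^{2n}$ and $1-h\leq t\leq1$, define
\[
\phi=x+\chi_\nu(x)\sum_{i=1}^2a_i\Big(\frac{t-1}h\Big)\zeta_i,\qquad
w_\zeta(t,x,v)=u\big(t,\phi,(\partial_t+v\cdot\partial_x)\phi\big),
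\]
with $w_\zeta=u$ outside the chart. Thus $w_\zeta(1-h)=u(1-h)$, and $w_\zeta(1)=u(x+\zeta_1,v+\zeta_2/h)$ over $\Omega_\nu'$.

This change of variables preserves $\partial_t+v\cdot\partial_x$ up to a derivative in $v$, whose coefficient comes from $(\partial_t+v\cdot\partial_x)^2\phi$. Hence
\[
(\partial_t+L_V+b_2:\partial_v^2+b_1\cdot\partial_v+b_0)w_\zeta=0.
\]
The coefficients are holomorphic in $\zeta$ near $0$, the matrix $b_2$ does not depend on $v$, and
\[
|b_2|\leq C|\zeta|,\qquad|b_1|+|b_0|\leq C|\zeta|(|v|^2+p).
\]

Let $\tilde w_\zeta$ solve the same initial value problem with $b_1$ and $b_0$ replaced by zero where $|v|^2>C_1p$. For complex $\zeta$ with $|\zeta|\leq cp^{-1/4}$, where $c$ depends on $C_1$, Lemma \ref{lem:evol} applies with $\mu=p^{3/2}+C$. So $\tilde w_\zeta(1)$ is holomorphic in $\zeta$, with norm at most $\ee^{\mu h}\leq C\ee^p$. For real $\zeta$, the difference $w_\zeta-\tilde w_\zeta$ solves the truncated equation with zero initial data and a source supported in $|v|^2>C_1p$. If $C_1$ is large, \eqref{eq:gauss} bounds this source by $C\ee^{-2p}$. Hence $\|w_\zeta(1)-\tilde w_\zeta(1)\|\leq C\ee^{-p}$.

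Now reduce $c$ and replace $\tilde w_\zeta(1)$ by its Taylor polynomial of degree $p$. We find that the translate $u(\cdot+\zeta_1,\cdot+\zeta_2)\in L^2(\Omega_\nu'\times\R^n)$ is within $C\ee^{-p}$ of a polynomial $\pi_p(\zeta)$ of degree at most $p$ on the real box
\[
|\zeta_1|_\infty\leq cp^{-1/4},\qquad|\zeta_2|_\infty\leq cp^{1/4}.
\]
Since $u\in\Sch$, Markov's inequality and interpolation show that each derivative of $\pi_p$ at $0$ converges to the corresponding derivative of $u$.

A polynomial of degree $p$ bounded by one on $[-l,l]$ has $j$-th derivative at most $(\ee p/l)^j$ at $0$, by Bernstein's inequality. Apply this to $\pi_{p+1}-\pi_p$ and sum over $p$:
\[
\|\partial_x^a\partial_v^{a'}u\|_{L^2(\Omega_\nu'\times\R^n)}\leq C\sum_{p\geq4}\ee^{-p}(Cp^{5/4})^{|a|}(Cp^{3/4})^{|a'|}.
\]
Sobolev embedding gives $|\partial_v^{a'}u|\leq C^{d+1}d^{3d/4}$ for $|a'|=d$, which proves the statements on the Taylor series. It also bounds all derivatives of order $j$ by $(Cj)^{Cj}$. Interpolating with \eqref{eq:gauss} on cubes of fixed size adds a factor $\ee^{-c|v|^2}$ to these bounds. Returning to the variables $y$ gives the bound on $|u|_j$.
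\end{proof}

\section{Recurring symbols}\label{app:symbols}

\begin{itemize}
\item $|\cdot|_j$, $\|\cdot\|_s$, and the bilinear form $[\cdot,\cdot]$ are defined in Section \ref{s:sector}.
\item $T$ is the time in Proposition \ref{prop:sector}.
\item $r$ is the size of the spectral parameter; $\mathcal D_r$ is in Definition \ref{def:nondeg}.
\item $\Phi_0$ is the first variation \eqref{eq:variation}; $\Phi_1,\dots,\Phi_{n+1}$ are in \eqref{eq:Phi}.
\item $J$, $B$, and the smoothing operator $S$ are in Definition \ref{def:regular}.
\item $\Lambda=B^A$ and $\sigma=\Lambda^{-J}$ are the frequency scale and amplitude in \eqref{eq:W}.
\item $K$, $P$, and $Q_i$ are the parts of the conjugated operator; see \eqref{eq:Q}.
\item $g_k$ is the response \eqref{eq:g} to the frequency $k$, and $\rho$ is its velocity scale.
\end{itemize}

\end{document}
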